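\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{set}[thm]{Setup}

\def\P{{\mathbb P}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cD{{\mathcal D}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Compactifications of vector groups]{Equivariant compactifications of vector groups with Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the smooth complex projective varieties of Picard number one on which a vector group acts with an open orbit. They are the irreducible Hermitian symmetric spaces, the varieties of $a$-dimensional subspaces of $\C^{2a+1}$ isotropic for one or two general skew-symmetric forms, and three linear sections of the spinor tenfold. No assumption is made on the index, the polarization or the minimal rational curves.
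\end{abstract}

\maketitle

\section{Introduction}

A projective variety is an \emph{equivariant compactification of a vector group} if it contains a vector space $V$ as a dense open subset and the translations of $V$ extend to an action on it. These are the additive counterparts of toric varieties, but they have no comparable combinatorial description. The first case to understand is that of smooth varieties with irreducible boundary, that is, of Picard number one.

Hassett and Tschinkel started this classification in \cite{HT} and carried it out up to dimension three. Arzhantsev settled the case of flag varieties \cite{A}, and Fu and Montero the case of $n$-folds of index at least $n-2$ \cite{FM}. See \cite{AZ} for a survey.

A second line of work uses $\C^*$-actions. Fu and Hwang introduced \emph{Euler-symmetric} varieties, in which the homotheties of $V$ extend as well, and asked which of them are smooth \cite{FH4}. They conjectured that every smooth equivariant compactification of Picard number one is Euler-symmetric, and proved this when the variety of minimal rational tangents is smooth (see also \cite{FH2}). They had already classified the case of rank two, in which a general line of $V$ closes up to a conic \cite{FH3}. In higher rank, the Hermitian symmetric spaces have been characterized under further hypotheses \cite{Liu,OS}.

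Here we give the complete list.

\begin{thm}\label{main}
A smooth complex projective variety $X$ of Picard number one is an equivariant compactification of a vector group if and only if it is either:
\begin{itemize}
\item[\ref{main}.1.] an irreducible Hermitian symmetric space of compact type, or
\item[\ref{main}.2.] the variety of $a$-dimensional subspaces of $\C^{2a+1}$, $a\geq 2$, isotropic for a general skew-symmetric form, or
\item[\ref{main}.3.] the variety of $a$-dimensional subspaces of $\C^{2a+1}$, $a\geq 2$, isotropic for two general skew-symmetric forms, or
\item[\ref{main}.4.] a linear section of codimension $1$, $2$ or $3$ of the spinor tenfold $\mathbb S\subset\P^{15}$, general among those containing a fixed $\P^4\subset\mathbb S$.
\end{itemize}
\end{thm}

The varieties in \ref{main}.2 are odd symplectic grassmannians \cite{Mi}. Those in \ref{main}.3 are odd analogues of the bisymplectic grassmannians of \cite{Be}; they have dimension $2a$ and index three. Since Euler-symmetric varieties are equivariant compactifications \cite[Thm.~3.7]{FH4}, the theorem also answers the question of Fu and Hwang in Picard number one.

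The paper is organized as follows. Section \ref{sec:prelim} collects the results we quote and treats the examples. In Section \ref{sec:secant} we extend the homotheties to $X$, and we identify the Bia{\l}ynicki-Birula strata of $V$ with the secant strata of the variety $S\subset\P(V)$ of directions of lines. The smoothness of $X$ thus controls every point of every secant variety of $S$. In Section \ref{sec:zero} we show that $S$ is a rational normal curve if its secant defect is zero. The case of positive defect, which leads to Jordan algebras, is solved in Section \ref{sec:proof}.

\subsection{Conventions and definitions}
We work over $\C$. Projective spaces and bundles parametrize lines. We write $H$ for the hyperplane class of $\P(V)$ and for its pullbacks. A smooth variety $S\subset\P(V)$ is \emph{prime} if it is Fano and $\Pic(S)=\Z H$. The \emph{vertex} of a form $N$ is the space of vectors $u$ with $N(x+u)=N(x)$ for all $x$. We refer to \cite{Ko} for rational curves, to \cite{Mc} for Jordan algebras and to \cite{Z} for Severi varieties.

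\section{Preliminaries}\label{sec:prelim}

We first recall the Bia{\l}ynicki-Birula decomposition \cite{BB,CS}.

\begin{rem}\label{bb}
Let $\C^*$ act on a projective manifold $X$, and let $F$ be a fixed point or a fixed component. We denote by $X^+(F)$ and $X^-(F)$ the sets of points $x$ such that $tx$ has its limit in $F$ for $t\to0$ and $t\to\infty$, respectively. For a component $F$ they are smooth, locally closed and locally trivial over $F$. Their fibers $X^\pm(p)$ are equivariantly isomorphic to the parts of $T_pX$ of positive and negative weight. The cells $X^+(F)$ are the successive differences of a filtration of $X$ by closed subsets. If $d(F)=\dim X^-(p)$, then $b_i(X)=\sum_F b_{i-2d(F)}(F)$.
\end{rem}

In the next two statements $S\subsetneq\P(V)$ is smooth, irreducible, nondegenerate and linearly normal.

\begin{thm}[{\cite[Thm.~2.2]{IR}}]\label{ir}
If two general points of $S$ lie on an irreducible conic of $S$, then $S$ is prime, or it is:
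\begin{itemize}
\item[\ref{ir}.1.] the variety of $a\times(a+c)$ matrices of rank one whose left $a\times a$ block is symmetric, with $a\ge2$, $c\geq0$ (a quadratic Veronese variety or an inner projection of one), or
\item[\ref{ir}.2.] a Segre variety $\P^a\times\P^c$, with $a,c\ge1$, or
\item[\ref{ir}.3.] a hyperplane section of $\P^a\times\P^c$, with $a,c\geq2$.
\end{itemize}
\end{thm}

\begin{thm}[Fu--Hwang]\label{fh}\leavevmode
\begin{itemize}
\item[\ref{fh}.1.] \cite[Sect.~2]{FH3} Assume that $S$ is prime and cut out by quadrics as a scheme, and that the image $X'$ of $\P(\C\oplus V)$ under the system of quadrics through $S\subset\P(V)$ is smooth. Then $X'$ is a quadric, $\mathbb S$, the Cayley plane or a variety of \ref{main}.4. All of these occur, and they are equivariant compactifications of $V$.
\item[\ref{fh}.2.] \cite[Main Thm.]{FH1}, \cite[Sect.~7]{FH3} Assume that $S$ is prime and that its secant variety is not $\P(V)$. Suppose there is a nonzero symmetric bilinear map $\Phi:V\times V\to V$ such that $\Phi(v,V)$ lies in the affine tangent space of $S$ at $[v]$ for all $[v]\in S$. Then $S$ is $\Gr(2,a)$, $a\geq6$, or the Cayley plane.
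\end{itemize}
\end{thm}

\begin{thm}[{\cite[Thm.~3.4]{PR}}]\label{pr}
Every Cremona transformation of bidegree $(2,2)$ is linearly equivalent to the adjoint map $x\mapsto x^\#$ of a Jordan algebra of rank three.
\end{thm}

A Hermitian symmetric space is an equivariant compactification of the unipotent radical of a parabolic subgroup. The two other series are handled by the following lemma.

\begin{lemma}\label{examples}
The varieties of \ref{main}.2 and \ref{main}.3 are smooth equivariant compactifications of a vector space $V$, of Picard number one. The directions of the lines of $V$ of degree one form, respectively, the variety \ref{ir}.1 with $c=1$ and the rational normal curve of degree $2a-1$.
\end{lemma}

\begin{proof}
Let $\nu\in\{1,2\}$ be the number of forms. Let $W$ be the space of polynomials in $z$ of degree $<a$, and $U$ the dual of the space of polynomials of degree $\leq a$. By Kronecker's normal form we may take $\C^{2a+1}=W\oplus U$, with $W$ and $U$ isotropic, $\omega_1(f,\lambda)=\lambda(f)$ and $\omega_2(f,\lambda)=\lambda(zf)$. By Bertini's theorem the section defining $X$ in the grassmannian is transverse to zero.

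The isotropic graphs form the linear space $V\subset\Hom(W,U)$ of maps $\phi$ such that $\omega_i(f,\phi g)$ is symmetric for $i\leq\nu$. It consists of the $a\times(a+1)$ matrices with symmetric left block if $\nu=1$, and of the Hankel matrices if $\nu=2$. The maps $1+\phi$ preserve the forms, so $V$ acts on $X$.

Let $\C^*$ scale $U$. At a fixed point $W'\oplus U'$ with $\dim U'=j$, the negative part of the tangent space is the kernel of a surjection
$$\Hom(U',W/W')\longrightarrow(\textstyle\bigwedge^2U'^*)^{\oplus\nu}.$$
Its dimension is $j^2-\nu\binom j2\geq j$. For $j=0$ we get a single point, and for $j=1$ the projectivized set of rank one matrices of $V$, which is irreducible. Hence $b_0(X)=b_2(X)=1$. Finally, the Pl\"ucker degree of the line $\C\phi$ is the rank of $\phi$.
\end{proof}

\section{Compactifications and secant varieties}\label{sec:secant}

From now on we work in the following situation.

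\begin{set}\label{setup}
$X\not\cong\P^n$ is a smooth equivariant compactification of $V=\C^n$ of Picard number one. Then $D=X\setminus V$ is a prime divisor, $L=\cO(D)$ is the ample generator of $\Pic(X)$, and $X$ is Fano. We regard $A_k=H^0(X,kL)$ as a space of polynomials on $V$, and we denote by $s$ the section defining $D$.
\end{set}

The translation fields generate $T_X$ over $V$, so every rational curve meeting $V$ is free. A general deformation of such a curve is therefore transverse to $D$ and avoids any given subset of codimension two.

Our first step is the statement conjectured in \cite[Conj.~5.1]{FH4}.

\begin{prop}\label{euler}
A general minimal rational curve of $X$ has degree one and is the closure of an affine line of $V$. The homotheties of $V$ extend to a $\C^*$-action on $X$.
\end{prop}

\begin{proof}
Let $f:\P^1\to X$ be a general minimal rational curve, so that $f^*T_X=\cO(2)\oplus\cO(1)^{\mu}\oplus\cO^q$. After a translation we may assume $f(0)=0$ and $f(\infty)\in D$. Write $x(t)\in V$ for $f(t)$.

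The sections of the positive part of $f^*T_X$ which are tangent to $D$ at $\infty$ form a sheaf $\mathcal P\cong\cO(1)^{\mu+1}$. Let $V_0$ be the kernel of the surjection $V\to H^0(\cO^q)$ given by the translation fields. These fields give a map $V_0\otimes\cO\to\mathcal P$ which is invertible at $t=0$, and we write it as $1+t\theta$ with $\theta\in\operatorname{End}(V_0)$. As $V$-valued functions, the sections of $\mathcal P$ are then
$$(1+t\theta)^{-1}(v+tv'),\qquad v,v'\in V_0.$$
The section $x'(t)$ vanishes at $\infty$, so $x'(t)=(1+t\theta)^{-1}a$ with $a\in V_0$. A derivative has no residue at $\infty$, hence $a$ lies in the generalized kernel of $\theta$. Thus $x$ is a polynomial, say of degree $e+1$, and $L\cdot f=1$.

Assume $e\geq1$. Let $M$ be the component containing $f$ of the space of maps of degree one sending $0$ to $0$ and $\infty$ into $D$. It is smooth, and $K=M/\C^*$ is projective because curves of degree one do not break. Hence $M$ is a closed submanifold of the space of nonzero $V$-valued polynomials of degree $\leq e+1$, and
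$$T_xM=\{t(1+t\theta)^{-1}v:\ v\in V_0\}.$$
In particular $\theta^{e+1}=0$. Denote by $c(y)$ the coefficient of $t^{e+1}$ in a polynomial $y$. The vector $w=c(x)$ is a multiple of $\theta^ea$, so $tw\in T_xM$. As $x$ is general, the linear vector field $y\mapsto t\,c(y)$ is tangent to $M$. Its flow $y\mapsto y+\beta t\,c(y)$ therefore preserves $M$. It also preserves the subspace $T_xM$, because $c(T_xM)\subset\ker\theta$. Rescaling $t$ we find that
$$x(\alpha t)+\beta tw\in M,\quad\text{with tangent space }\{t(1+\alpha t\theta)^{-1}v:\ v\in V_0\}.$$
This holds for $\alpha\neq0$, and by continuity for all $(\alpha,\beta)\neq0$.

We have obtained a curve $\P^1\subset K$ along which the map $\tau:y\mapsto[y'(0)]$ is an immersion with constant tangent space $\P(V_0)$, and which $\tau$ maps isomorphically onto a line. So $T_K$ is ample on this curve, and its deformations through $[x]$ dominate $K$. Their images are lines through $[a]$ tangent to $\P(V_0)$. Hence $\tau(K)\subset\P(V_0)$, and $V_0$ does not depend on $x$. If $V_0\neq V$, the closure of a hyperplane of $V$ parallel to $V_0$ misses a general minimal curve, which is impossible in Picard number one. Thus $q=0$, $-K_X=(n+1)L$ and $X\cong\P^n$ by \cite{KO}, a contradiction.

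Therefore $e=0$. The order of the pole of a polynomial along $D$ equals its degree on a general minimal line. This degree is invariant under homotheties, so these act on $X=\operatorname{Proj}\bigoplus A_k$.
\end{proof}

\begin{notn}\label{level}
Fix $k$ with $kL$ very ample, and let $A_{k,i}\subset A_k$ be the space of forms of degree $i$. The \emph{level} of $x\in X$ is
$$\ell(x)=\max\{i/k:\ \sigma(x)\neq0\text{ for some section }\sigma\in A_{k,i}\}.$$
The point $\pi(x)=\lim_{t\to\infty}tx$ is obtained by keeping only the coordinates of degree $k\ell(x)$. So $\ell(x)$ is the weight of $L$ at $\pi(x)$, an integer. The set $\{\ell\leq j\}$ is closed and $\pi$ is a morphism on $\{\ell=j\}$. In particular $X^-(p)$ is closed in $\{\ell\geq\ell(p)\}$.

We put $V_j=V\cap\{\ell=j\}$. For $w\in V_j$, $j\geq 1$, the closure $C_w$ of $\C w$ has degree $j$. We denote by $r$ the level of a general vector and by $S$ the image of $V_1$ in $\P(V)$.
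\end{notn}

\begin{lemma}\label{weights}
Let $0\neq w\in V$ and let $F$ be the fixed component containing $p=\pi(w)$. The positive weights of $T_pX$ are equal to $1$, and the translation fields generate the normal space of $X^-(F)$ at $p$.
\end{lemma}

\begin{proof}
The pullback of $T_X$ to $C_w$ splits equivariantly as $\bigoplus\cO(1-\lambda)$, where $\lambda$ runs over the weights of $T_pX$. It is nef, so $\lambda\leq1$. The translation fields generate its maximal trivial quotient at $0$, hence everywhere.
\end{proof}

The last step of the next proof is the weight argument for local cohomology used in \cite{Te}.

\begin{lemma}\label{lines}
There is exactly one fixed component $F_1$ of level one, and $X^+(F_1)$ is open and dense in $D$. The system $V^*\subset A_1$ maps $X^+(F_1)$ regularly onto $S$. The variety $S\cong F_1$ is smooth, irreducible and linearly normal, and it determines $X$.
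\end{lemma}

\begin{proof}
We have $X^+(0)=V$ and $b_2(X)=1$, so there is a unique component $F_1$ with $d(F_1)=1$, and $X^+(F_1)$ is open and dense in $D$. For $p\in F_1$ the curve $X^-(p)$ is transverse to $D$. Its closure is thus a curve $C_w$ of degree one, and $\ell(p)=1$. Conversely, if $p$ is fixed of level one, then $X^-(p)\cap D=\{p\}$, so $p\in F_1$. It follows that $V_1=X^-(F_1)\setminus F_1$ and $S\cong F_1$.

The invariant map $X\dashrightarrow\P(V)$ is defined at $p=\pi(w)\in F_1$, with value $[w]$. So it is defined on $X^+(F_1)$ and has image $S$ there. By Proposition \ref{euler} and its proof, $A_k$ consists of the polynomials of degree $\leq k$ on all lines with direction in $S$. Hence $S$ determines $X$.

Let $Y=V\cup X^+(F_1)$. A section of $\cO_S(1)$ pulls back to a section of $L|_{D\cap Y}$ of degree one. The obstruction to lifting it to a linear form lies in the part of degree one of $H^1(Y,\cO)\subset H^2_{X\setminus Y}(X,\cO)$. The latter group is filtered by subquotients of the spaces
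$$H^0\big(X^+(F),\Sym^i\mathcal N\otimes\det\mathcal N\big),\qquad i\geq 0,$$
where $d(F)=2$ and $\mathcal N$ is the normal bundle of $X^+(F)$. Functions on $X^+(F)$ have degree $\geq0$ and normal vectors have degree $\geq1$. So these spaces live in degrees $\geq2$, and the obstruction vanishes.
\end{proof}

Set $m=\dim S$, and let $\Sigma_j\subset V$ be the closure of the set of sums of $j$ vectors of $V_1$. A \emph{decomposition} of $w\in V_j$ is an expression $w=v_1+\dots+v_j$ with $v_i\in V_1$.

\begin{prop}\label{secant}
We have $\Sigma_j=V\cap\{\ell\leq j\}$. For $1\leq j\leq r$ the set $V_j$ is smooth and irreducible, and it is open in a cell $X^-(F_j)$. Put $d_j=d(F_j)$. For every $w\in V_j$ the following hold.
\begin{itemize}
\item[\ref{secant}.1.] There are a linear subspace $\Pi_w\subset V$ of dimension $d_j$ and a form $N_w$ of degree $j$ on $\Pi_w$, with $N_w(w)=1$, such that the fiber of $\pi:V_j\to F_j$ through $w$ is $\{N_w\neq0\}$. Both depend algebraically on $w$.
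\item[\ref{secant}.2.] If $w=\sum v_i$ is a decomposition, then the $v_i$ are independent vectors of $\Pi_w$ and $N_w(\sum a_iv_i)=\prod a_i$. The form $N_w$ has multiplicity at least $j-1$ at all points of $V_1\cap\Pi_w$.
\end{itemize}
Moreover:
\begin{itemize}
\item[\ref{secant}.3.] For $w\in V_j$ and $w'\in\Pi_w$ general, $w'$ lies in the span of a decomposition of $w$.
\end{itemize}
\end{prop}

\begin{proof}
Let $v_1,\dots,v_j\in V_1$ and $\sigma\in A_k$. Then $\sigma(\sum a_iv_i)$ has degree $\leq k$ in each $a_i$. Hence $\ell\leq j$ on $\Sigma_j$, and
\begin{equation}\label{mono}
\sigma\Big(\sum a_iv_i\Big)=\sigma\Big(\sum v_i\Big)\prod a_i^k\qquad\text{for }\sigma\in A_{k,kj}.
\end{equation}
So all vectors of level $j$ in the span of the $v_i$ have the same image under $\pi$.

Let $\gamma:\P^1\to X$ have degree $j$, with $\gamma(\infty)=0$. A general deformation of $\gamma$ meets $D$ transversely at $j$ points of $X^+(F_1)$. By Lemma \ref{lines} it has simple poles there, with residues in $V_1$. After a small translation, we see that $\gamma$ is a limit of curves
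\begin{equation}\label{partial}
t\longmapsto\sum_{i=1}^j\frac{v_i}{t-t_i},\qquad v_i\in V_1.
\end{equation}
Taking $\gamma(t)=w/t$ gives $V_j\subset\Sigma_j$. Thus $V_j=\Sigma_j\setminus\Sigma_{j-1}$ is irreducible, and nonempty for $j\leq r$. It is therefore the trace on $V$ of a single cell.

Let $p=\pi(w)$, and let $\Pi_w$ be the closure in $V$ of $J=X^-(p)\cap V$. Choose coordinates $y_i$ on $X^-(p)$, homogeneous of degrees $-\lambda_i<0$, and trivialize $L$ equivariantly on $X^-(p)$. Then $s$ becomes a polynomial $s(y)$ of degree $-j$.

Two general points $u,u'\in J$ lie on a curve $y(t)$ with $\deg y_i\leq\lambda_i$, whose vector of coefficients of the $t^{\lambda_i}$ lies in $J$. This curve tends to $0\in V$ as $t\to\infty$, and it has degree $\deg s(y(t))=j$. By \eqref{partial}, the pair $(u,u')$ is a limit of pairs lying in the span of $j$ vectors of $V_1$. This proves \ref{secant}.3. By continuity of $\pi$, it also shows that a general linear combination of $u$ and $u'$ lies in $J$. Hence $\Pi_w$ is linear.

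Take $\sigma\in A_{k,kj}$ with $\sigma(p)\neq0$. On $J$ the polynomial $\sigma$ is a constant multiple of $s(y)^{-k}$. So $1/s(y)$ extends to a form of degree $j$ on $\Pi_w$, which we normalize to get $N_w$. It is nonzero exactly on $J$, because $X^-(p)$ is closed in $\{\ell\geq j\}$. Since $\Pi_w$ is the tangent space of the fiber of $\pi$, both objects vary algebraically. Finally, \ref{secant}.2 follows from \eqref{mono} and from the fact that $N_w^k$ has degree $\leq k$ on lines with direction in $S$.
\end{proof}

In particular $S$ is nondegenerate. Moreover $r\geq2$, since $S=\P(V)$ would give $X=\P^n$. We write $T_w\subset V$ for the tangent space of $V_j$ at $w$, and we put
$$\varepsilon_j=j(m+1)-\dim V_j,\qquad\delta=\varepsilon_2.$$
Thus $\delta$ is the secant defect of $S$.

\begin{lemma}\label{count}
Let $2\leq j\leq r$, let $v_1,\dots,v_j\in V_1$ be general and let $w=\sum v_i$. Then $V_1\cap\Pi_w$ has a single component $\Gamma_i$ through $v_i$, of dimension $g_j$ independent of $i$, and
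$$\varepsilon_j=jg_j-d_j,\qquad 2d_j\leq j(g_j+1),\qquad d_j-1\geq(j-1)g_j-\varepsilon_{j-1}.$$
\end{lemma}

\begin{proof}
Near $(v_i)$, the fiber of the dominant map $V_1^j\dashrightarrow F_j$ is $(V_1\cap\Pi_w)^j$. Generic smoothness and symmetry give the first assertion and $j(m+1)=\dim F_j+jg_j$. The formula for $\varepsilon_j$ follows. By \ref{secant}.3 we have $\dim F_j+2d_j\leq j(m+1)+j$, which is the first inequality. The sum maps $\Gamma_1\times\dots\times\Gamma_{j-1}$ into $\{N_w=0\}$, and its fiber has dimension $\leq\varepsilon_{j-1}$ at $(v_1,\dots,v_{j-1})$. This gives the second one.
\end{proof}

\begin{lemma}\label{two}
For every $p\in F_2$ the weights of $X^-(p)$ are equal to $-1$, and $V^*$ embeds $X^-(p)$ linearly in $V\otimes L_p$. We have $d_2=\delta+2$. For $w\in V_2$ the set $S\cap\P(\Pi_w)$ is the quadric $\{N_w=0\}$, and $N_w$ is nondegenerate for general $w$.
\end{lemma}

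\begin{proof}
On $X^-(p)$ the sections in $V^*$ give a $V$-valued polynomial $P(y)$ of degree $-1$. It vanishes only at $p$, since the other points of $X^-(p)$ lie in $V\setminus0$ or in $X^+(F_1)$. This proves the first assertion. The zeros of $N_w$ are the vectors of $\Pi_w$ of level $\leq1$, so $g_2=d_2-1$ and $\delta=d_2-2$.

Let $p=\pi(w)$. The map $P$ identifies $s(y)$ with a multiple of $N_w$. The translation fields are tangent to $D$, so by Lemma \ref{weights} the cell $X^-(F_2)$ is transverse to $D$ along $X^-(p)\setminus\{p\}$. By generic smoothness, the quadric cone $\{s(y)=0\}$ is smooth away from $p$ when $p$ is general.
\end{proof}

\section{Compactifications of secant defect zero}\label{sec:zero}

The goal of this section is the following.

\begin{prop}\label{zero}
If $\delta=0$, then $S$ is a rational normal curve of degree $2r-1$.
\end{prop}

Assume $\delta=0$. If $3\leq j\le r$ and $\varepsilon_{j-1}=0$, Lemma \ref{count} gives $(j-2)g_j\leq j-2$. By induction,
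$$g_j=1,\qquad d_j=j,\qquad\varepsilon_j=0\qquad\text{for }2\leq j\leq r,$$
and so $n=r(m+1)$. If $w$ has a decomposition, \ref{secant}.2 shows that it is a basis of $\Pi_w$ and that $V_1\cap\Pi_w$ consists of the coordinate axes. So the decomposition is unique up to order, and $N_w$ has vertex zero.

We need a form of Terracini's lemma that is valid at special points.

\begin{lemma}\label{terracini}
Let $w\in V_j$ and $v\in V_1$ satisfy $w+v\in V_{j+1}$, and let $\Xi$ be the vertex of $N_w$. Then $N_{w+v}$ has vertex $\Xi$. If $V_1\cap(v+\Xi)$ is finite, then $T_{w+v}=T_w\oplus T_v$.
\end{lemma}

\begin{proof}
We have
$$\Pi_{w+v}=\Pi_w\oplus\C v,\qquad N_{w+v}(u+cv)=c\,N_w(u)\quad(u\in\Pi_w).$$
This is clear if $w$ has a decomposition, and it follows in general by continuity. The first assertion is then immediate. Note that $c$ is a simple factor of $N_{w+v}$.

The sum is a map from $V_j\times V_1$ to $V_{j+1}$ near $(w,v)$, and these manifolds have the same dimension. If $(w',v')$ is close to $(w,v)$ and has the same sum, it gives the same factor $c$, so $v'\in v+\Xi$. Hence the map is finite at $(w,v)$. A general point $z$ close to $w+v$ has a decomposition, and only one linear factor of $N_z$ is close to $c$. This factor determines the preimage of $z$. The local degree is therefore one, and the map is a local isomorphism.
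\end{proof}

If $v\notin T_w$, then $w+cv\notin\Sigma_j$ for small $c\neq0$. Consequently:
\begin{equation}\label{dich}
\text{if $w$ has a decomposition and $v\in V_1\setminus T_w$, then $T_w\cap T_v=0$.}
\end{equation}

The determinant of $T_{v_1}\oplus\dots\oplus T_{v_r}\to V$ is a nonzero section $\Delta$ of the line bundle $(K_S+(m+1)H)^{\boxtimes r}$ on $S^r$. The first part of the next lemma is a version of an argument of \cite{CMR}.

\begin{lemma}\label{proj}
For general $w\in V_j$, $j<r$, the projection of $S$ from $T_w$ is birational onto its image. Let $Z\subset\P^{2m+1}$ be this image for $j=r-2$, with $Z=S$ if $r=2$. Then the second fundamental form of $Z$ at a general point has no kernel and contains at least $m$ independent quadrics. Finally, $\Delta$ vanishes to order $m+3$ along a general arc through the diagonal $[v_1]=[v_2]$.
\end{lemma}

\begin{proof}
For the first assertion we may take $j=r-1$, since this projection factors through the others. Choose local coordinates $(z,z')$ on $V$ at $w$ with $V_{r-1}=\{z'=0\}$. By \eqref{dich}, the map
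$$(w',v,c)\longmapsto\big(z(w'+cv),\ z'(w'+cv)/c,\ c\big)$$
on $V_{r-1}\times V_1\times\C$ is a local isomorphism at $(w,v,0)$ whenever $v\notin T_w$. Two different such vectors $v$, congruent modulo $T_w$, would thus give a general vector near $w$ two decompositions with different small terms. This contradicts uniqueness.

Let $\varphi(z_1,\dots,z_m)\in V_1$ be a general local parametrization of $S$, and denote its derivatives at $0$ by subscripts. Then $u=\varphi_1\in V_2$. The total space of the secant bundle over $\operatorname{Hilb}^2(S)$ maps birationally to $\Sigma_2$. The map is quasi-finite over $V_2$, because a subscheme whose span contains $w\in V_2$ lies in the finite scheme $S\cap\P(\Pi_w)$. By Zariski's main theorem it is an open immersion over $V_2$. At the tangent subscheme spanning $u$, the image of its differential is spanned by the $2m+2$ vectors
\begin{equation}\label{jets}
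\varphi,\quad\varphi_i,\quad\varphi_{1i}\quad(1\leq i\leq m),\quad\varphi_{111}.
\end{equation}
They are therefore a basis of $T_u$.

The vertex of $N_u$ is zero or a point of $S$, and $S$ is not a cone. So Lemma \ref{terracini} applies repeatedly and gives $V=T_u\oplus T_{v_3}\oplus\dots\oplus T_{v_r}$ for general $v_i$. The independence of the $\varphi_{1i}$ in this sum yields the assertions on $Z$. For $v_1=\varphi(0)$ and $v_2=\varphi(c,0,\dots,0)$, Taylor expansion shows that the leading term of $\Delta$ is $c^{m+3}$ times a nonzero multiple of the determinant of \eqref{jets} and $T_{v_3},\dots,T_{v_r}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
If $m=1$, then $S\subset\P^{2r-1}$ is rational by Lemma \ref{proj} and linearly normal, as required. We assume $m\geq2$ and seek a contradiction.

\smallskip
\emph{The components of $\{\Delta=0\}$.} Say that a component \emph{involves} the index $i$ if it dominates $S^{r-1}$ under the projection forgetting the $i$-th factor. Otherwise it is a pullback by this projection. By Lemma \ref{terracini}, any point of $S$ can be completed to an $r$-tuple with $\Delta\neq0$. So each component involves at least two indices. Any two indices are involved in some component, namely one containing the corresponding diagonal.

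Let $([v_i])$ be a general point of a component involving $1$ and $2$. Let $\tau:S\dashrightarrow Z$ be the projection from $T_{v_3+\dots+v_r}$, and put $y_i=\tau([v_i])$. The tuple becomes general when we omit $v_1$ or $v_2$. By \eqref{dich}, each of $y_1,y_2$ lies in the embedded tangent space of $Z$ at the other.

Now fix all $v_i$ except $v_2$. Then $y_2$ describes a prime divisor $B\subset Z$ contained in $T_{y_1}Z$. The Gauss map of $Z$ is generically finite, so for general $y_2\in B$ we get
$$y_1\in T_{y_1}Z\cap T_{y_2}Z=T_{y_2}B.$$
Hence $B$ is a cone with vertex $y_1$. Its lines give a divisor in the base locus of the second fundamental form at $y_1$. As this form contains two independent quadrics, that divisor is unique and is a hyperplane. So $B$ is the unique $\P^{m-1}\subset Z$ through $y_1$, and $Z$ is swept out by a one-parameter family of such spaces. We call them rulings.

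It follows that exactly one component $\cD_{12}$ involves $1$ and $2$. It is defined by the condition that $y_1$ and $y_2$ lie on the same ruling. By symmetry the components of $\{\Delta=0\}$ are the $\cD_{ij}$, and there are two possibilities:
\begin{itemize}
\item[(a)] $\cD_{12}$ is the pullback of a divisor of $S\times S$;
\item[(b)] $\cD_{12}$ involves a third index. It then involves all of them, and it is the only component.
\end{itemize}
Let $R\subset S$ be the strict transform of a general ruling. In both cases, every component of the restriction of $\{\Delta=0\}$ to a general slice $S\times\{\mathrm{pt}\}$ is numerically equivalent to $R$.

\smallskip
\emph{The divisors $R$ and $H-2R$ are ample.} Let $U\subset V_1^r$ be the set where $\Delta\neq0$, and let $U^\circ$ be the set of tuples with sum in $V_r$. Then $U^\circ\subset U$ by Lemma \ref{terracini}. The sum is \'etale on $U$, so $U\setminus U^\circ$ has codimension at least $m+1$.

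By uniqueness of decompositions, $U^\circ$ is a connected \'etale cover of degree $r!$ of an open cone in $V$. Since $V$ is simply connected, this cone misses a hypersurface $\{h=0\}$ with $h$ homogeneous. Then $h(\sum v_i)$ is a unit on $U$. It is therefore homogeneous in each $v_i$, and by symmetry its degrees are equal and positive. So it is a section of $(\kappa H)^{\boxtimes r}$, $\kappa>0$, whose zeros lie in $\{\Delta=0\}$. Restricting to a slice we obtain $H\equiv\alpha R$ with $\alpha>0$.

A ruling and its first order deformation span a vector space of dimension at most $2m$ in $\C^{2m+2}$. So a pencil of hyperplanes is tangent to $Z$ along it. Hence $G=H-2R$ is effective and nonzero, and it is ample because $G\equiv(\alpha-2)R$.

\smallskip
\emph{Conclusion.} Every curve in $S$ has degree at least three. In case (a), Lemma \ref{terracini} shows that $a_1v_1+a_2v_2$ never has level two for a pair in $\cD_{12}$. So $S$ contains lines, which is absurd. In case (b) we have $K_S+(m+1)H=eR$, where $e\leq m+3$ by Lemma \ref{proj}. Then
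$$-K_S=(m+1)G+(2m+2-e)R$$
is ample and has degree at least $2m>m+1$ on every curve. This contradicts Mori's theorem on rational curves in Fano manifolds.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

By Proposition \ref{zero} we may assume that $\delta\geq1$. Two general points of $S$ then lie on a smooth quadric of dimension $\delta$, so Theorem \ref{ir} applies. For $r\geq3$ we show that three general points lie on a Severi variety, as they do in Zak's Scorza varieties \cite{Z}.

\begin{lemma}\label{severi}
Let $\delta\geq1$ and $r\geq3$. For general $w\in V_3$, the variety $\Gamma=S\cap\P(\Pi_w)$ is a Severi variety of dimension $2\delta$. Moreover $\varepsilon_3=3\delta$.
\end{lemma}

\begin{proof}
Write $w=v_1+v_2+v_3$ with $v_i$ general, and put $p=\pi(w)$, $\Pi=\Pi_w$, $N=N_w$, $g=g_3$ and $d=d_3$. The identification of $X^-(p)\cap V$ with $\{N\neq0\}$ has the form $x=P(y)/s(y)$, where $P$ has degree $-2$. We normalize $s(y)=1/N(x)$.

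If $P(y)\neq0$, then $y$ lies in $V$ or in $X^+(F_1)$, so its isotropy group is trivial by Lemma \ref{weights}. Hence $P$ vanishes on the subspace of weight $-2$, and it involves only the coordinates of degree $-1$. As $y\mapsto x$ is injective and equivariant, there are no other coordinates.

On the span of a decomposition, $y(\sum a_iv_i)$ is a Laurent polynomial of degree $-1$. Let $a_1\to\infty$ with $a_2a_3\neq0$ fixed. By \eqref{mono} the limit point has level three, so it lies in $X^-(p)$ and $y$ stays bounded. By symmetry, $y=\sum y^{(i)}/a_i$, and the vectors $y^{(i)}$ are independent. Together with \ref{secant}.3 this shows that $Q=Ny$ is a quadratic map on $\Pi$, without common factor. It vanishes on every term of every decomposition of a vector of $\{N\neq0\}$, and $P(Q(x))=N(x)x$.

By Theorem \ref{pr}, $\Pi$ is a Jordan algebra of rank three whose adjoint is $Q$, up to a linear isomorphism. Passing to an isotope, we may assume that its unit is $w$; its norm is then $N$. Let $T$ be the trace. From $v_i^\#=0$ and $T(v_i)=1$ we see that the $v_i$ are primitive orthogonal idempotents. The Peirce decomposition is
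$$\Pi=\C v_1\oplus\C v_2\oplus\C v_3\oplus J_{12}\oplus J_{13}\oplus J_{23}.$$
The Zariski tangent space of $\{x^\#=0\}$ at $v_1$ is $\C v_1\oplus J_{12}\oplus J_{13}$. Since $Q$ vanishes on $\Gamma_1$, we get $g-1\leq\dim J_{12}+\dim J_{13}$, and similarly at $v_2$ and $v_3$. The sum of these inequalities is $3g+3\leq2d$. By Lemma \ref{count} they are equalities, and its last inequality gives
$$\dim J_{ij}=(g-1)/2\leq\delta.$$

On the other hand, $x^\#$ vanishes on the smooth quadric cone in $\Pi_{v_1+v_2}\subset\Pi$. The tangent spaces of this cone at $v_1$ and $v_2$ meet in a subspace of dimension $\delta$, which lies in $J_{12}$. Hence $\dim J_{12}=\delta$ and $\Pi_{v_1+v_2}=\C v_1\oplus\C v_2\oplus J_{12}$. On this space the quadric has the equation
$$T(x^\#)=a_1a_2-\tfrac12T(u^2),\qquad x=a_1v_1+a_2v_2+u.$$
So the trace form is nondegenerate on $J_{12}$, and likewise on the other Peirce spaces. Therefore $\Pi$ is semisimple, and it is simple because $J_{ij}\neq0$.

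The locus $\{x^\#=0\}$ is then the cone over a Severi variety of dimension $2\delta=g-1$, so it is the closure of $\Gamma_1$. It is also the singular locus of $\{N=0\}$, so it contains $V_1\cap\Pi$ by \ref{secant}.2. Finally $\varepsilon_3=3g-d=3\delta$.
\end{proof}

\begin{prop}\label{high}
If $\delta\geq1$, $r\geq3$ and $S$ is prime, then $S$ is $\Gr(2,a)$ or the Cayley plane.
\end{prop}

\begin{proof}
Let $\Omega\subset S\times S$ be the open set of pairs $([x],[y])$ such that $x+y\in V_2$ and $N_{x+y}$ is nondegenerate. Take $\Gamma$ as in Lemma \ref{severi}. Two distinct points of $\Gamma$ which are not joined by a line of $\Gamma$ lie on a smooth quadric of dimension $\delta$ in $\Gamma$. By \ref{secant}.2 and Lemma \ref{two} this quadric spans $\Pi_{x+y}$, so the pair lies in $\Omega$. The remaining pairs have codimension at least two in $\Gamma\times\Gamma$, for each of the four Severi varieties. As $S$ is prime, every divisor of $S\times S$ meets $\Gamma\times\Gamma$ in codimension at most one. Thus the complement of $\Omega$ has codimension at least two.

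Fix $\xi\in V^*$. For a pair in $\Omega$, let $q$ be the bilinear form of $N_{x+y}$, and define $\xi^\sharp\in\Pi_{x+y}$ by $q(\xi^\sharp,\cdot)=\xi$. Put
$$\Phi(x,y)=\xi(x)y+\xi(y)x-q(x,y)\,\xi^\sharp.$$
This does not change when $q$ is rescaled, so it is a symmetric section of $V\otimes\cO(1,1)$ over $\Omega$. It extends to $S\times S$, and by linear normality it is a bilinear map. Since $q(\Phi(x,y),x)=0$, we have $\Phi(x,y)\in T_x$. Choosing $\xi^\sharp\neq0$ orthogonal to $x$ and $y$ at one pair shows that $\Phi\neq0$ for some $\xi$. We conclude by \ref{fh}.2.
\end{proof}

For $r=2$ the classification is that of \cite{FH3}, once we know that $L$ is very ample.

\begin{prop}\label{low}
If $\delta\geq1$, $r=2$ and $S$ is prime, then $X$ is a quadric, $\mathbb S$, the Cayley plane or a variety of \ref{main}.4.
\end{prop}

\begin{proof}
Put $b=m-\delta$ and $F=F_2$. Then $n=m+b+2$ and $\dim F=2b$. If $b=0$, then $S$ and $X$ are quadrics, so assume $b>0$.

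By Lemma \ref{two} we have a subbundle $\Pi\subset V\otimes\cO_F$ of rank $\delta+2$, with
$$B=\P(\Pi)=(X^-(F)\setminus F)/\C^*.$$
The section $s$ defines a divisor $E\in|2H-L|$, where $L$ is pulled back from $F$. The map $B\to\P(V)$ is an isomorphism outside $E$. Moreover $E=(X^+(F_1)\setminus F_1)/\C^*$ is a $\P^b$-bundle over $S$, and $L$ restricts to $\cO(1)$ on its fibers. Hence $B$ is the blow-up of $\P(V)$ along $S$, and $\Pic(F)=\Z L$. Write $\det\Pi^*=cL$. Computing $K_B$ from the two projections gives
$$-K_F=(b+c)L.$$
The form $s$ induces a generic isomorphism $\Pi\to\Pi^*\otimes L^{-1}$, so $2c\geq\delta+2$ and $c\geq2$.

The conics through two general points of $S$ lie in the quadric through these points. They form a family of dimension $\delta-1$, so their anticanonical degree is $m+\delta$. Thus $b$ is even and $S$ has index $m-b/2$. Let $[x]\in S$ be general. As $2H-E$ is nef, every trisecant line of $S$ lies in $S$. So $S\cap\P(T_x)$ consists of $[x]$ and the lines of $S$ through it, and has dimension at most $m-b/2-1$. Choose a linear space $\Lambda\subset\P(T_x)$ of dimension $b/2$ disjoint from $S$.

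For $[z]\in\Lambda$ we have $x\in\Pi_z$ by continuity. So the map $\Lambda\to F$ factors through the fiber $\P^b$ of $E$ over $[x]$, and $\cO_{\P^b}(1)$ pulls back to $\cO_\Lambda(2)$. We compute $\ch T_F$ on $\Lambda$ in two ways, using the relative Euler sequence of $B\to F$ along $\Lambda\subset B$ and along $\P^b\subset B$. With $u=e^H$ this gives
$$(n-\ch\Pi)\,u=m+(b+1)u^2+u^{-2}-\ch\Pi.$$
Dividing by $u-1$ we find, modulo $H^{b/2}$,
$$\ch\Pi=m+1+u^{-1}+u^{-2}-(b+1)u,\qquad c(\Pi)=\frac{(1-H)(1-2H)}{(1+H)^{b+1}}.$$
Since $\Pi$ comes from $\P^b$, its Chern class is an integral polynomial in $2H$. The same then holds for $(1+H)^{b+1}/(1-H)$ modulo $H^{b/2}$, that is,
$$\sum_{i\leq j}\binom{b+1}{i}\equiv0\pmod{2^j}\qquad\text{for }j<b/2.$$
If $b\geq6$, the case $j=2$ gives $b\equiv4\pmod8$. Then $b\geq12$, and the case $j=3$ makes $\binom{b+1}3$ divisible by $4$. This forces $8\mid b$, a contradiction. So either $b=2$, or $b=4$ and $c=(b+4)/2=4$. In both cases $b+c\geq\dim F$. By \cite{KO}, $F$ is a projective space or a quadric, and $L|_F$ is very ample.

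Now $H^0(F,L)=H^0(B,2H-E)$ is the space $I_2$ of quadrics through $S$. These quadrics therefore cut out $S$ as a scheme. We have $A_1=\C s\oplus V^*\oplus I_2$, and this system has no base point on the fixed locus. So it defines a finite equivariant morphism from $X$ onto the variety $X'$ of \ref{fh}.1. The morphism is injective on the fixed locus. Its differential is injective on each weight space at a fixed point: at $0$ by $V^*$; along $F_1$ by $s$, $V^*$ and $I_2$ in the weights $-1$, $0$ and $1$; and along $F$ by $V^*$ and $I_2$ in the weights $-1$ and $0$. The subset of $X'$ over which it is not an isomorphism is closed, invariant and has no fixed point, so it is empty. We conclude by \ref{fh}.1.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
We saw in Section \ref{sec:prelim} that all the listed varieties are equivariant compactifications. Conversely, let $X$ be as in \ref{setup}, and recall that $S$ determines $X$.

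If $\delta=0$, Proposition \ref{zero} and Lemma \ref{examples} give \ref{main}.3. If $\delta\geq1$ and $S$ is prime, we apply Propositions \ref{high} and \ref{low}. The varieties $\Gr(2,a)$ and the Cayley plane are the varieties of directions of lines of the spinor varieties and of $E_7/P_7$, respectively.

There remain the three cases of Theorem \ref{ir}. In each of them $S$ is the variety of rank one elements of a linear space of matrices $V$. In case \ref{ir}.2, $X$ is a grassmannian. In the other two, all decompositions of a general $w\in V_2$ lie in the $2\times2$ block given by the row and column spaces of $w$. This block is not contained in $V$, so $d_2=3$ and $\delta=1$.

In case \ref{ir}.1 with $c\geq2$, the space $V$ does contain some full $2\times2$ block. A general matrix $w$ of that block has $\dim\Pi_w\geq4$ by \ref{secant}.2, contradicting $d_2=3$. So either $c=0$ and $X$ is a Lagrangian grassmannian, or $c=1$ and we get \ref{main}.2.

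In case \ref{ir}.3 we have $r\geq3$. Three general vectors of $V_1$ determine a $3\times3$ block, which meets $V$ in dimension $8$ and $V_1$ in dimension $4$. Hence $\varepsilon_3\geq12-8=4$, whereas $\varepsilon_3=3$ by Lemma \ref{severi}. So this case does not occur.
\end{proof}

\begin{thebibliography}{CMR}

\bibitem[A]{A} I. Arzhantsev, \emph{Flag varieties as equivariant compactifications of $\mathbb G_a^n$}, Proc. Amer. Math. Soc. 139 (2011).

\bibitem[AZ]{AZ} I. Arzhantsev and Y. Zaitseva, \emph{Equivariant completions of affine spaces}, Russian Math. Surveys 77 (2022).

\bibitem[Be]{Be} V. Benedetti, \emph{Bisymplectic Grassmannians of planes}, J. Algebraic Combin. 53 (2021).

\bibitem[BB]{BB} A. Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973).

\bibitem[CS]{CS} J. B. Carrell and A. J. Sommese, \emph{Some topological aspects of $\C^*$ actions on compact Kaehler manifolds}, Comment. Math. Helv. 54 (1979).

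\bibitem[CMR]{CMR} C. Ciliberto, M. Mella and F. Russo, \emph{Varieties with one apparent double point}, J. Algebraic Geom. 13 (2004).

\bibitem[FH1]{FH1} B. Fu and J.-M. Hwang, \emph{Classification of non-degenerate projective varieties with non-zero prolongation and application to target rigidity}, Invent. Math. 189 (2012).

\bibitem[FH2]{FH2} B. Fu and J.-M. Hwang, \emph{Uniqueness of equivariant compactifications of $\C^n$ by a Fano manifold of Picard number 1}, Math. Res. Lett. 21 (2014).

\bibitem[FH3]{FH3} B. Fu and J.-M. Hwang, \emph{Special birational transformations of type $(2,1)$}, J. Algebraic Geom. 27 (2018); arXiv:1501.04410.

\bibitem[FH4]{FH4} B. Fu and J.-M. Hwang, \emph{Euler-symmetric projective varieties}, Algebr. Geom. 7 (2020); arXiv:1707.06764.

\bibitem[FM]{FM} B. Fu and P. Montero, \emph{Equivariant compactifications of vector groups with high index}, C. R. Math. Acad. Sci. Paris 357 (2019).

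\bibitem[HT]{HT} B. Hassett and Y. Tschinkel, \emph{Geometry of equivariant compactifications of $\mathbb G_a^n$}, Internat. Math. Res. Notices (1999).

\bibitem[IR]{IR} P. Ionescu and F. Russo, \emph{Conic-connected manifolds}, J. Reine Angew. Math. 644 (2010).

\bibitem[KO]{KO} S. Kobayashi and T. Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. 13 (1973).

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Liu]{Liu} Y. Liu, \emph{A characterization of irreducible Hermitian symmetric spaces of tube type by $\C^*$-actions}, arXiv:2302.04472.

\bibitem[Mc]{Mc} K. McCrimmon, \emph{A taste of Jordan algebras}, Springer, 2004.

\bibitem[Mi]{Mi} I. A. Mihai, \emph{Odd symplectic flag manifolds}, Transform. Groups 12 (2007).

\bibitem[OS]{OS} G. Occhetta and L. E. Sol\'a Conde, \emph{Characterizing rational homogeneous spaces via $\C^*$-actions}, arXiv:2405.05654.

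\bibitem[PR]{PR} L. Pirio and F. Russo, \emph{Extremal varieties 3-rationally connected by cubics, quadro-quadric Cremona transformations and rank 3 Jordan algebras}, arXiv:1109.3573; published as \emph{The XJC-correspondence}, J. Reine Angew. Math. 716 (2016).

\bibitem[Te]{Te} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).

\bibitem[Z]{Z} F. L. Zak, \emph{Tangents and secants of algebraic varieties}, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.

\end{thebibliography}

\end{document}
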